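\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Dbar}{\overline{\Delta}}
\newcommand{\Gbar}{\overline{\Gamma}}
\newcommand{\PGammaL}{\mathrm{P}\Gamma\mathrm{L}}
\newcommand{\POmega}{\mathrm{P}\Omega}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
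\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Semilinear groups over abelian fields]{The inverse Galois problem over abelian number fields: semilinear groups and groups of prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group between a finite simple classical group and its projective semisimilarity group is a Galois group over an abelian number field. There is no restriction on the dimension or on the finite field. This extends the realizations of Bely\u{\i} to groups that involve field automorphisms. We obtain the same conclusion for all almost simple groups with socle $\PSL_n(q)$ or ${}^2G_2(q)$, and for all extensions of these groups with solvable kernel. We also show that every transitive permutation group of prime degree $\ell$ is a Galois group over a subfield of $\Q(\zeta_\ell)$. The field automorphisms arise from the constant field of a rigid cover of the projective line.
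\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and results}

It is not known whether every finite group is a Galois group over $\Q$, even for the groups $\PSL_2(q)$. Much more is known if the base is allowed to be an abelian extension of $\Q$. Bely\u{\i} \cite{Belyi} realized the finite simple classical groups over such fields, and Malle \cite{Malle} treated many exceptional groups, including the small Ree groups. See Malle--Matzat \cite[Chapter II]{MM} for an account.

The next groups to consider are the almost simple ones, those with $S \leq G \leq \Aut(S)$ for a nonabelian simple group $S$. Diagonal automorphisms are covered by Bely\u{\i}'s construction. Field automorphisms are not, and the realizations that we know for groups containing them require either a large dimension or a special field. V\"olklein \cite{Volklein} treats families of linear and unitary groups whose dimension is large compared with $q$. In dimension $2$, the group $\PGammaL_2(16)$ was realized over $\Q$ by Jones--Roberts \cite{JR}, and its subgroup of index $2$ only recently, by van Bommel--Costa--Elkies--Keller--Schiavone--Voight \cite{vB}.

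Over abelian number fields, we remove all conditions on the dimension and the field. Notation for the classical groups is recalled in \S\ref{sec:classical}.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group with solvable radical $R$. Suppose that $G/R$ is almost simple, and that its socle $S$ is a classical group or a Ree group ${}^2G_2(q)$. If $S=\POmega_8^+(q)$ or $S=\Sp_4(2^f)$, suppose also that $G/R$ lies in the projective semisimilarity group of the natural module.

Then $G \cong \Gal(L\,|\,k)$ for a Galois extension $L$ of an abelian number field $k$.
\end{theorem}

In particular, the theorem applies to $\PGammaL_n(q)$, $\Aut(\PSL_n(q))$ and $\Aut(\PSU_n(q))$ whenever their socle is nonabelian simple. For permutation groups of prime degree we can say where the base field lies.

\begin{theorem}\label{thm:prime}
Every transitive permutation group of prime degree $\ell$ is a Galois group over a subfield of $\Q(\zeta_\ell)$.
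\end{theorem}

Theorem \ref{thm:main} also covers most multiply transitive groups.

\begin{corollary}\label{cor:twotrans}
Let $G$ be a finite $2$-transitive group. Suppose that no composition factor of $G$ is a Suzuki group or a group $G_2(2^f)$ with $f \geq 2$. Then $G$ is a Galois group over an abelian number field. In particular, this holds for every finite $3$-transitive group.
\end{corollary}

For the group $M_{23}$, these last two statements rely on its recent realization over $\Q$ by Huang--Jackson--Lee--Poonen--Pries--Zhang \cite{M23}.

Our results fall short of the inverse Galois problem over $\Q$ for these groups, because the base field depends on the group. We also do not realize field automorphisms over $\Q^{\mathrm{ab}}$ itself; see Remark \ref{rmk:limits}.

\subsection{Overview}

We start from a rigid triple of matrices over a finite field of characteristic $p$, viewed as a local system on $\PP^1 \smallsetminus \{0,1,\infty\}$. Applying Frobenius to the entries of a matrix raises its eigenvalues to the $p$th power. An element of $\Gal(\Qbar\,|\,\Q)$ has the same effect on the local monodromies if its cyclotomic character is congruent to $p$ modulo a suitable integer. By rigidity, the two operations give isomorphic local systems. So the associated cover descends to the decomposition field of $p$ in a cyclotomic field, and over that field its arithmetic monodromy group contains the field automorphisms.

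The ingredients of this argument are known. The rigidity of triples containing a pseudo-reflection is Bely\u{\i}'s criterion \cite{Belyi}, and its general linear form is due to Katz \cite{Katz} and Strambach--V\"olklein \cite{SV}. Descent by matching a Galois conjugate of a representation with a twist of its coefficients is formulated for number fields in \cite{vB}. In dimension $2$, the fields of definition of the covers are studied by Clark--Voight \cite{CV}, and the constant field extension is visible in the examples of \cite{JR}. What we add is a uniform descent statement for rigid triples, a choice of generators to which it applies for every classical group and every small Ree group, and the passage to all intermediate groups.

\subsection{Structure of the article}

In \S\ref{sec:descent} we prove the descent criterion, and we explain how to pass to subgroups and to extensions with solvable kernel. In \S\ref{sec:generators} we construct the triples. The results stated above are proved in \S\ref{sec:applications}.

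\section{Field automorphisms via rigid triples}\label{sec:descent}

The main result of this section is Theorem \ref{thm:descent}.

\subsection{Group theory setup}

Let $\F$ be a finite field of characteristic $p$. We write $\varphi$ for the automorphism of $\GL_n(\F)$ that raises each entry to the $p$th power, and $\iota$ for the inverse transpose. These automorphisms commute, and they act on $\PGL_n(\F)$. A bar denotes the image modulo scalars, and $\sim$ denotes conjugacy in $\GL_n(\F)$.

For $g \in \GL_n(\F)$, let $z(g)$ be the dimension of the centralizer of $g$ in the matrix algebra. Then $z(g) \geq n$. If $g$ is a pseudo-reflection, meaning that $\rk(g-1)=1$, then $z(g)=(n-1)^2+1$.

Let $\mathbf p \in \Zhat^\times$ have component $1$ at $p$ and component $p$ at every other prime.

\begin{lemma}\label{lem:power}
Let $g \in \GL_n(\F)$.
\begin{enumerate}
\item[(a)] We have $\varphi(g) \sim g^{\mathbf p}$ and $\iota(g) \sim g^{-1}$.
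\item[(b)] If $m \in \Zhat^\times$ and $\lambda^m=\lambda$ for every eigenvalue $\lambda$ of $g$, then $g^m \sim g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugacy can be tested over $\overline{\F}$, so we may suppose that $g=\lambda u$ with $u$ a unipotent Jordan block. Then $\varphi(g)=\lambda^p u=g^{\mathbf p}$. Every matrix is conjugate to its transpose, which gives the rest of (a). For (b), the elements $u$ and $u^m$ generate the same group. Hence $u-1$ and $u^m-1$ generate the same ideal of $\F[u]$, and $u^m$ also has a single Jordan block.
\end{proof}

\subsection{Rigidity}

We call $(g_0,g_1,g_\infty) \in \GL_n(\F)^3$ a \textsf{rigid triple} if $g_0g_1g_\infty=1$, the group $\langle g_0,g_1\rangle$ is irreducible, and
\begin{equation}\label{eqn:rigid}
z(g_0)+z(g_1)+z(g_\infty) > n^2 .
\end{equation}
If $g_0$ is a pseudo-reflection, then \eqref{eqn:rigid} is automatic, because the left side is at least $(n-1)^2+1+2n=n^2+2$. The next lemma is standard \cite{Katz,SV}, and we include its proof.

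\begin{lemma}\label{lem:rigid}
Let $(g_0,g_1,g_\infty)$ be a rigid triple. Suppose that $h_0h_1h_\infty=1$ and $h_t \sim g_t$ for $t=0,1,\infty$. Then the two triples are simultaneously conjugate in $\GL_n(\F)$.
\end{lemma}

\begin{proof}
The triples define representations $V$ and $V'$ of the group $\Lambda=\langle \gamma_0,\gamma_1,\gamma_\infty \mid \gamma_0\gamma_1\gamma_\infty\rangle$. For any finite-dimensional representation $M$ of $\Lambda$, Scott's inequality \cite{Scott} says that
\[ \sum_t \codim M^{\gamma_t} \geq \codim M^{\Lambda}+\codim (M^*)^{\Lambda}. \]
Take $M=\Hom(V,V')$. Then $\dim M^{\gamma_t}=z(g_t)$, so
\[ \dim \Hom_\Lambda(V,V')+\dim\Hom_\Lambda(V',V) \geq \sum_t z(g_t)-n^2>0. \]
Since $V$ is irreducible and $\dim V=\dim V'$, a nonzero map in either direction is an isomorphism.
\end{proof}

\subsection{Descent}

Fix a rigid triple $(g_0,g_1,g_\infty)$, and let $X$ be the group that it generates. Let $N$ be a positive integer prime to $p$ such that
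\begin{equation}\label{eqn:N}
g_t^m \sim g_t \quad \text{for $t=0,1,\infty$ and all $m \in \Zhat^\times$ with $m \equiv 1 \pmod N$.}
\end{equation}
By Lemma \ref{lem:power}(b), the least common multiple of the orders of the eigenvalues of the $g_t$ is such an integer.

Let $C$ be either $\langle\varphi\rangle$ or $\langle\varphi\rangle\times\langle\iota\rangle$, and let $A$ be the normalizer of $\Xbar$ in $\PGL_n(\F) \rtimes C$. Let $k \subseteq \Q(\zeta_N)$ be the fixed field of the subgroup $\langle p\rangle$, respectively $\langle p,-1\rangle$, of $(\Z/N\Z)^\times$.

\begin{theorem}\label{thm:descent}
Suppose that $A \cap \PGL_n(\F)=\Xbar$ and that the centralizer of $\Xbar$ in $A$ is trivial. Then there is a Galois extension $L \supseteq k(T)$ with group $A$, unramified outside $\{0,1,\infty\}$. Its field of constants $k_1$ is contained in $\Q(\zeta_N)$, and $\Gal(L\,|\,k_1(T))=\Xbar$.
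\end{theorem}

\begin{proof}
Let $U=\PP^1 \smallsetminus\{0,1,\infty\}$, let $\Pi=\pi_1(U_k)$, and let $\pi=\pi_1(U_{\Qbar}) \trianglelefteq \Pi$. By the Riemann existence theorem, $\pi$ is the profinite completion of $\Lambda$, with $\gamma_t$ generating an inertia group at $t$. Let $\chi \colon \Pi \to \Zhat^\times$ be the cyclotomic character. For $\sigma \in \Pi$, the element $\sigma\gamma_t\sigma^{-1}$ is conjugate in $\pi$ to $\gamma_t^{\chi(\sigma)}$; see \cite[Chapter I]{MM}. Define $\rho \colon \pi \to X$ by $\rho(\gamma_t)=g_t$.

Let $\sigma \in \Pi$. By the definition of $k$, there are $i,j \geq 0$ with $\chi(\sigma) \equiv (-1)^jp^i \pmod N$, where $j=0$ if $C=\langle\varphi\rangle$. Choose any such pair and put $c=\varphi^i\iota^j \in C$. By \eqref{eqn:N} and Lemma \ref{lem:power}(a),
\[ \rho(\sigma\gamma_t\sigma^{-1}) \sim g_t^{\chi(\sigma)} \sim g_t^{(-1)^j\mathbf p^i} \sim c(g_t) \qquad (t=0,1,\infty). \]
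The triple $(c(g_t))_t$ is rigid. So by Lemma \ref{lem:rigid} there is an element $\beta(\sigma) \in \PGL_n(\F)\,c$ such that
\begin{equation}\label{eqn:beta}
\overline\rho(\sigma\gamma\sigma^{-1})=\beta(\sigma)\,\overline\rho(\gamma)\,\beta(\sigma)^{-1} \quad\text{for all } \gamma \in \pi .
\end{equation}

Equation \eqref{eqn:beta} shows that $\beta(\sigma) \in A$. It also determines $\beta(\sigma)$ uniquely in $A$, since $\Xbar$ has trivial centralizer. Hence $\beta \colon \Pi \to A$ is a homomorphism whose restriction to $\pi$ is $\overline\rho$. Its kernel is the kernel of the conjugation action of $\Pi$ on the finite group $\pi/\ker\overline\rho$, so it is continuous.

Given $c=\varphi^i\iota^j \in C$, there is $\sigma \in \Pi$ with $\chi(\sigma)\equiv(-1)^jp^i \pmod N$, and then $\beta(\sigma)$ maps to $c$. Thus $\beta(\Pi)$ maps onto $C$. It also contains $\Xbar=A\cap\PGL_n(\F)$, so $\beta$ is surjective.

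Let $L$ be the extension cut out by $\beta$. Its geometric Galois group is $\beta(\pi)=\Xbar$. If $\chi(\sigma)\equiv 1 \pmod N$, then we may take $c=1$, so $\beta(\sigma) \in \Xbar$. Therefore $k_1 \subseteq \Q(\zeta_N)$.
\end{proof}

\begin{remark}\label{rmk:limits}
We have $\Gal(k_1\,|\,k) \cong A/\Xbar$. So when $A \neq \Xbar$, the extension $L$ is not regular over $k$, and after base change to $\Q^{\mathrm{ab}}$ only $\Xbar$ remains. For this reason, every enlargement of the base field below has to be kept disjoint from $k_1$.
\end{remark}

\subsection{Subgroups and solvable kernels}

For an integer $M \geq 1$, let $F_M$ be the field generated over $\Q$ by all roots of unity of order prime to $M$. It is unramified at the primes dividing $M$.

\begin{lemma}\label{lem:FM}
Let $k$ be an abelian number field and let $K=kF_M$. Then $K$ is Hilbertian, its Brauer group is trivial, and its absolute Galois group is projective.
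\end{lemma}

\begin{proof}
An abelian extension of a Hilbertian field is Hilbertian, by a theorem of Kuyk \cite[Theorem 16.11.3]{FJ}.

Let $v$ and $\ell$ be primes. By Zsigmondy's theorem, for every large $e$ there is a prime $r$ such that $v$ has order $\ell^e$ modulo $r$. These primes are distinct for distinct $e$, so all but finitely many of them are prime to $M$. Hence every local degree of $K$ at a finite place is divisible by $\ell^\infty$ for every $\ell$. The field $K$ is also totally imaginary. It therefore has cohomological dimension at most $1$ \cite[Chapter II, \S 3.3, Proposition 9]{Serre}, which gives the other two assertions.
\end{proof}

A Galois extension of $K$ with finite group $G$ arises by base change from a Galois extension with group $G$ of a number field contained in $K$. This number field is abelian. So it is enough to realize our groups over fields of the form $kF_M$.

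\begin{prop}\label{prop:subgroup}
In the situation of Theorem \ref{thm:descent}, let $G \leq A$. Suppose that the subfield of $L\Qbar$ fixed by $G \cap \Xbar$ has genus $0$. Then $G$ is a Galois group over an abelian number field.
\end{prop}

\begin{proof}
Let $E=L^G$, and let $k' \subseteq k_1$ be its field of constants. Then $E\Qbar=(L\Qbar)^{G\cap\Xbar}$, so $E$ is the function field of a conic over $k'$.

Since $L \cap \Qbar \subseteq \Q(\zeta_N)$, we have $L \cap F_N=\Q$. As $F_N$ is Galois over $\Q$, the fields $L$ and $F_N$ are linearly disjoint over $\Q$. Hence $\Gal(LF_N\,|\,EF_N)=G$. By Lemma \ref{lem:FM}, the conic has a point over $K=k'F_N$, so $EF_N$ is a rational function field over $K$. Since $K$ is Hilbertian, a suitable specialization is a Galois extension of $K$ with group $G$.
\end{proof}

The next argument is the one that Iwasawa \cite{Iwasawa} used over $\Q^{\mathrm{ab}}$.

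\begin{prop}\label{prop:solvable}
Let $R$ be a solvable normal subgroup of a finite group $G$. If $G/R$ is a Galois group over an abelian number field, then so is $G$.
\end{prop}

\begin{proof}
Let $G/R=\Gal(L\,|\,k)$ with $k$ abelian, and let $M$ be the product of the primes that ramify in $L$. The field $L \cap F_M$ is unramified over $\Q$ at every prime, so it equals $\Q$. Hence $G/R$ is a Galois group over $K=kF_M$.

We show that $G$ is a Galois group over $K$. By induction along the derived series, we may suppose that $R$ is abelian. By projectivity, the surjection from the absolute Galois group of $K$ onto $G/R$ lifts to $G$. The image $H$ of a lift is a Galois group over $K$, and $G=RH$. Over a Hilbertian field, every finite split embedding problem with abelian kernel has a proper solution \cite[Proposition 16.4.5]{FJ}. Therefore $R \rtimes H$ is a Galois group over $K$, and so is its quotient $G$.
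\end{proof}

\section{Generating triples}\label{sec:generators}

In this section we find rigid triples for the classical groups and the small Ree groups. Such triples are constructed case by case in \cite{Belyi,Malle} and \cite[Chapter II]{MM}. We prove the precise statements that we need.

\subsection{Notation}\label{sec:classical}

We follow Kleidman--Liebeck \cite[Chapter 2]{KL}. Let $V=\F^n$ carry the zero form, or a nondegenerate hermitian, alternating or quadratic form. We assume that $n \geq 2$, $3$, $4$ or $7$, respectively, and in the last case that $p$ is odd if $n$ is odd. Let $\Omega \leq \Delta \leq \Gamma$ be the usual quasisimple group, the group of similarities, and the group of semisimilarities. We omit the small cases in which $S=\overline\Omega$ is not nonabelian simple. Every finite simple classical group is isomorphic to one of these groups $S$.

In the linear case with $n \geq 3$, put $C=\langle\varphi\rangle\times\langle\iota\rangle$ and $A=\Gbar\langle\iota\rangle$. In all other cases, put $C=\langle\varphi\rangle$ and $A=\Gbar$. We use the following facts from \cite[Chapter 2]{KL}.
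\begin{enumerate}
\item[(C1)] The group $\Omega$ is absolutely irreducible. Its normalizers in $\GL(V)$ and $\Gamma\mathrm{L}(V)$ are $\Delta$ and $\Gamma$.
\item[(C2)] The group $A$ acts faithfully on $S$. It equals $\Aut(S)$ unless $S=\POmega_8^+(q)$ or $S=\Sp_4(2^f)$.
\item[(C3)] In the linear, unitary and symplectic cases, $\Dbar/S$ is cyclic. In the orthogonal case it has order $2$ if $n$ is odd or $p=2$, and otherwise it is dihedral of order $4$ or $8$.
\end{enumerate}

\subsection{Classical groups}

\begin{prop}\label{prop:gens}
There exist $a,b \in \Delta$ such that $a$ is a pseudo-reflection and $\langle \overline a,\overline b\rangle=\Dbar$. Outside the orthogonal case, we may take $a \in \Omega$.
\end{prop}

Suppose first that $\Dbar/S$ is cyclic. Take $a$ to be a transvection in $\Omega$, or a reflection in the orthogonal case (an orthogonal transvection if $p=2$). Burness--Guralnick--Harper \cite{BGH} prove that if every proper quotient of a finite group is cyclic, then every nontrivial element belongs to a generating pair. This applies to $\Dbar$ and provides $b$.

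For the rest of this subsection, $V$ is an orthogonal space of even dimension $n \geq 8$ over $\F=\F_q$ with $q$ odd. Let $\mu$ generate $\F_q^\times$.

\begin{lemma}\label{lem:basis}
There exist a basis $v_0,\dots,v_{n-1}$ of $V$ and a similarity $b$ with multiplier $\mu$ such that $(v_0,v_0)=2$, $(v_0,v_1)=1$, and $bv_i=v_{i+1}$ for $0 \leq i \leq n-2$.
\end{lemma}

\begin{proof}
Given $c_0,c_1,\ldots \in \F_q$, let $B_m$ be the symmetric matrix with entries $\mu^{\min(i,j)}c_{|i-j|}$ for $0 \leq i,j<m$. Put $d_m=\det B_m$ and $d_0=1$. Deleting the first row and column of $B_{m+1}$ leaves $\mu B_m$. So the Desnanot--Jacobi identity reads
\begin{equation}\label{eqn:DJ}
\mu^{m-1}d_{m-1}d_{m+1}=\mu^m d_m^2-e_m^2,
\end{equation}
where $e_m$ is the minor of $B_{m+1}$ obtained by deleting the last row and the first column. As a function of $c_m$, the minor $e_m$ is affine with slope $\pm\mu^{m-1}d_{m-1}$. If $d_{m-1} \neq 0$, it therefore takes every value in $\F_q$.

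Take $c_0=2$ and $c_1=1$. Then $d_1=2$ and $d_2=4\mu-1$ are nonzero, the latter because $\mu$ is not a square. For $m=2,\dots,n-2$ in turn, choose $c_m$ so that $e_m=0$. Then $d_{m+1} \neq 0$ by \eqref{eqn:DJ}.

Since $n-1$ is odd, $\nu=\mu^{n-1}d_{n-1}^2$ is not a square. The values $e^2-\nu$ for $e \in \F_q$ are nonzero, and the sum of the quadratic character over them is $-1$. So they meet both square classes. By \eqref{eqn:DJ} with $m=n-1$, we can choose $c_{n-1}$ so that $d_n$ lies in any prescribed square class. Hence, for a suitable choice, $V$ has a basis $v_0,\dots,v_{n-1}$ with Gram matrix $B_n$.

The map $v_i \mapsto v_{i+1}$ on the span of $v_0,\dots,v_{n-2}$ multiplies the form by $\mu$. As $n$ is even, the form on $V$ is isometric to its multiple by $\mu$. Witt's theorem extends the map to the required similarity $b$.
\end{proof}

We use the classification of finite irreducible reflection groups in odd characteristic, due to Zalesski\u{\i}--Sere\v{z}kin \cite{ZS}, in the following form. Let $q$ be odd and $n \geq 8$. Let $W \leq \mathrm O(V)$ be absolutely irreducible and generated by reflections, and suppose that its traces generate $\F_q$. Then one of the following holds:
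\begin{enumerate}
\item[(i)] $W$ contains $\Omega$;
\item[(ii)] $W$ is $S_{n+1}$, $S_{n+2}$ or $W(E_8)$, in its usual reflection representation modulo $p$;
\item[(iii)] $W$ is monomial over $\overline\F_q$.
\end{enumerate}

\begin{proof}[End of the proof of Proposition \ref{prop:gens}]
Take $b$ as in Lemma \ref{lem:basis}, and let $a$ be the reflection in $v_0$. Let $W$ be the group generated by the reflections $b^iab^{-i}$ for $i \in \Z$. It contains the reflections in $v_0,\dots,v_{n-1}$.

For each $i$, a $W$-stable subspace of $V \otimes \overline\F_q$ either contains $v_i$ or is orthogonal to it. Consecutive vectors $v_i$ are not orthogonal, so the subspace contains all of them or is orthogonal to all of them. Thus $W$ is absolutely irreducible. The product of the reflections in $v_0$ and $v_1$ has trace $n-4+\mu^{-1}$, so the traces generate $\F_q$.

Divide the reflections in $W$ into two families, according to the square class of the norm of the root. Both families are nonempty and stable under conjugation by $W$, and conjugation by $b$ interchanges them. This rules out (ii), where all reflections are conjugate.

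Suppose that (iii) holds. Each reflection in $W$ is either diagonal or induces a transposition of the $n$ lines. By irreducibility, $W$ induces the full symmetric group on these lines. Two reflections whose transpositions share exactly one point have a product of order $3$, so they are conjugate and do not commute. It follows that all nondiagonal reflections lie in one family, and that this family generates a nonabelian group. The other family generates a diagonal group. This is impossible, since the two families are conjugate under $b$.

Hence $W$ contains $\Omega$. It contains reflections of both families, so $W=\mathrm O(V)$. The multiplier of $b$ generates $\F_q^\times$, so $\langle a,b\rangle=\Delta$.
\end{proof}

\subsection{Ree groups}

Let $q=3^f$ with $f \geq 3$ odd, and let $S={}^2G_2(q) \leq \GL_7(q)$ in the standard basis of weight vectors. The group $S$ is stable under $\varphi$, and $\Aut(S)=S \rtimes\langle\varphi\rangle$. The natural module is absolutely irreducible, and its $f$ Frobenius twists are pairwise nonisomorphic \cite{Steinberg}.

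We recall some facts from Ward \cite{Ward} and Kleidman \cite{Kleidman}. Facts (R1) and (R2) also hold for ${}^2G_2(3)\cong\PGammaL_2(8)$.
\begin{enumerate}
\item[(R1)] A Sylow $3$-subgroup $P$ has order $q^3$, and distinct Sylow $3$-subgroups intersect trivially. The group $S$ has $q^2(q^2-q+1)$ involutions, and $q^2$ of them normalize $P$.
\item[(R2)] The nontrivial elements of $Z(P)$ are conjugate, have order $3$, and have centralizer $P$. Every element of order $3$ outside their conjugacy class commutes with an involution.
\item[(R3)] Up to conjugacy, the maximal subgroups of $S$ are $N_S(P)$, the groups
\[ C_2\times\PSL_2(q), \qquad (C_2^2\times C_{(q+1)/4})\rtimes C_6, \qquad C_{q\pm\sqrt{3q}+1}\rtimes C_6, \]
and the subfield subgroups ${}^2G_2(q_0)$ with $q=q_0^e$ and $e$ prime.
\end{enumerate}

\begin{prop}\label{prop:ree}
Let $1 \neq y \in Z(P)$. There is an involution $x$ with $\langle x,y\rangle=S$, and then $(x,y,(xy)^{-1})$ is a rigid triple in $\GL_7(q)$.
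\end{prop}

\begin{proof}
In each of the groups displayed in (R3), every element of order $3$ commutes with an involution. So a maximal subgroup containing $y$ is either $N_S(P)$ or a subfield subgroup $S_0\cong{}^2G_2(q_0)$.

By (R2), applied to $S$ and to $S_0$, the group $S_0$ contains at most $|S_0|/q_0^3$ conjugates of $y$. As $S_0$ is its own normalizer, $y$ lies in at most $(q/q_0)^3$ conjugates of $S_0$. Each of them has fewer than $q_0^4$ involutions. The numbers $q_0$ are distinct powers of $3$, none larger than $q^{1/3}$. So the number of involutions $x$ with $\langle x,y\rangle\neq S$ is at most
\[ q^2+q^3\sum_{q_0}q_0 \leq q^2+\tfrac32 q^{10/3}<q^2(q^2-q+1). \]
This proves the first assertion.

An involution has eigenspaces of dimensions $3$ and $4$, so $z(x)=25$. The weights of the natural module have heights $-3,\dots,3$. The element $y$ is a product of root elements for the highest short root and the highest long root of $G_2$, which have heights $3$ and $5$. Thus $y-1$ raises heights by at least $3$, and
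\[ \rk(y-1)\leq 4, \qquad \rk (y-1)^2\leq 1, \qquad (y-1)^3=0. \]
So the Jordan type of $y$ is dominated by $(3,2,2)$, and $z(y)\geq 3^2+3^2+1^2=19$. Finally, $25+19+7>7^2$.
\end{proof}

\section{Application to the inverse Galois problem}\label{sec:applications}

\subsection{Almost simple groups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:solvable}, we may suppose that $R=1$.

Let $S$ be classical. By (C2) and the hypothesis, $S \leq G \leq A$ with $A$ as in \S\ref{sec:classical}. Take $a,b$ as in Proposition \ref{prop:gens}, and put $X=\langle a,b\rangle$. Then $X\F^\times=\Delta$, so $X$ is irreducible and $(a,b,(ab)^{-1})$ is a rigid triple. By (C1), the normalizer of $\Xbar=\Dbar$ in $\PGL_n(\F)\rtimes C$ is $A$, and $A \cap \PGL_n(\F)=\Dbar$. By (C2), the centralizer of $\Dbar$ in $A$ is trivial. So Theorem \ref{thm:descent} gives an extension $L \supseteq k(T)$ with group $A$.

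Let $Y \to \PP^1_{\Qbar}$ be the cover with function field $(L\Qbar)^S$. It is Galois with group $D=\Dbar/S$, and its inertia groups are generated by the images of $a$, $b$ and $(ab)^{-1}$. We claim that $Y$ has genus $0$. If $a \in \Omega$ or $|D|=2$, then the cover has at most two branch points, and the claim follows. Otherwise $D$ is dihedral of order $4$ or $8$ by (C3). The three inertia generators generate $D$ and have product $1$, so they map to the three nontrivial elements of the abelianization $C_2^2$ of $D$. Their orders are therefore $2,2,2$ or $2,2,4$, and the Riemann--Hurwitz formula gives genus $0$.

The group $G \cap \Dbar$ contains $S$, so its fixed field in $L\Qbar$ also has genus $0$. Proposition \ref{prop:subgroup} now applies.

Let $S={}^2G_2(q)$ with $q \geq 27$. Use the triple of Proposition \ref{prop:ree} and $C=\langle\varphi\rangle$. Suppose that an element of $\PGL_7(q)$ normalizes $S$. It induces an inner automorphism composed with some $\varphi^i$. Since $S$ is perfect, the natural module is then isomorphic to its twist by $\varphi^i$, so $\varphi^i=1$. By Schur's lemma, the element lies in $S$. Hence the normalizer of $S$ in $\PGL_7(q)\rtimes C$ is $S\rtimes\langle\varphi\rangle=\Aut(S)$, and Theorem \ref{thm:descent} applies. Here $G \cap \Xbar=\Xbar$ has fixed field $\Qbar(T)$, so we conclude by Proposition \ref{prop:subgroup}.
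\end{proof}

\subsection{Groups of prime degree}

By Burnside's theorem and the classification of $2$-transitive groups \cite[Chapter 7]{Cameron}, a transitive group $G$ of prime degree $\ell$ is one of the following:
\begin{enumerate}
\item[(i)] a solvable group, $A_\ell$, $S_\ell$, $\PSL_2(11)$, $M_{11}$ or $M_{23}$;
\item[(ii)] a nonsolvable group with $\PSL_n(q) \leq G \leq \PGammaL_n(q)$, where $\ell=(q^n-1)/(q-1)$.
\end{enumerate}
The groups in (i) are Galois groups over $\Q$. See \cite{M23} for $M_{23}$ and \cite{MM} for the others.

Consider (ii). The integer $n$ is prime, and $\gcd(n,q-1)=\gcd(\ell,q-1)=1$. So $\PSL_n(q)=\PGL_n(q)$. If $n=2$, then $q \geq 4$ is even.

Let $\zeta \in \F_{q^n}^\times$ have order $\ell$. It has degree $n$ and norm $1$ over $\F_q$. Let $b \in \SL_n(q)$ be the companion matrix of its minimal polynomial. Let $c \in \SL_n(q)$ be the companion matrix of $(x-1)^n$ if $n \geq 3$, and of $x^2+x+1$ if $n=2$. Since $c-b$ has rank $1$, the element $a=cb^{-1}$ is a transvection.

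\begin{lemma}\label{lem:singer}
The images of $a$ and $b$ generate $\PGL_n(q)$.
\end{lemma}

\begin{proof}
The group $H=\langle a,b\rangle\F_q^\times$ contains the Singer subgroup $\langle b\rangle\times\F_q^\times=\F_{q^n}^\times$. By Kantor's theorem \cite{Kantor}, a subgroup of $\GL_n(q)$ that contains a Singer subgroup has a normal subgroup $\GL_{n/s}(q^s)$, naturally embedded, for some $s \mid n$. As $n$ is prime, either $H=\GL_n(q)$ or $H \leq \F_{q^n}^\times\rtimes\Gal(\F_{q^n}\,|\,\F_q)$.

Suppose that the second alternative holds. A nontrivial element of this semidirect product has a fixed space of dimension at most $1$. Since $a$ is a transvection, $n=2$. But then the order of $\overline H$ divides $2\ell$ with $\ell \geq 5$, while $\overline c$ has order $3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Only case (ii) remains. By Lemma \ref{lem:singer}, the triple $(a,b,c^{-1})$ is rigid. The element $a$ is unipotent, $b$ has order $\ell$, and $c$ is either unipotent or of order $3$ and conjugate to its inverse. So \eqref{eqn:N} holds with $N=\ell$.

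Theorem \ref{thm:descent}, with $C=\langle\varphi\rangle$, gives an extension $L \supseteq k(T)$ with group $\PGammaL_n(q)$ and with field of constants $k_1 \subseteq \Q(\zeta_\ell)$. The group $G$ contains $\PGL_n(q)=\Gal(L\,|\,k_1(T))$. Hence $L^G=k'(T)$ for a subfield $k' \subseteq k_1$. By Hilbert's irreducibility theorem, $G$ is a Galois group over $k'$.
\end{proof}

\begin{example}
The order of $2$ is $9$ modulo $73$ and $16$ modulo $257$. So $\PGammaL_3(8)\leq S_{73}$ is a Galois group over the subfield of degree $8$ of $\Q(\zeta_{73})$, and $\PGammaL_2(256)\leq S_{257}$ is a Galois group over the subfield of degree $16$ of $\Q(\zeta_{257})$.
\end{example}

\subsection{Multiply transitive groups}

\begin{proof}[Proof of Corollary \ref{cor:twotrans}]
We use the list of finite $2$-transitive groups in \cite[Chapter 7]{Cameron}.

Suppose that $G$ is almost simple. Its socle is not a Suzuki group, so it is alternating, sporadic, a small Ree group, or one of $\PSL_n(q)$, $\PSU_3(q)$ and $\Sp_{2m}(2)$ with $m \geq 3$. The groups $A_m$ and $S_m$ are Galois groups over $\Q$. So are the groups with sporadic socle that occur, namely the Mathieu groups, $\Aut(M_{22})$, $\mathit{HS}$ and $\mathit{Co}_3$ \cite{MM,M23}. Theorem \ref{thm:main} covers all the remaining cases, including the groups with socle $A_6\cong\PSL_2(9)$.

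Suppose that $G$ is affine, with solvable radical $R$. Under our hypothesis, $G/R$ is one of the following: the trivial group, $A_7$, an almost simple subgroup of a projective semilinear or projective semisimilarity group containing its linear or symplectic socle, or an almost simple group with socle $\PSL_2(5)$, $\PSL_2(9)$, $\PSL_2(13)$ or $\PSU_3(3)$. We conclude by Theorem \ref{thm:main} and Proposition \ref{prop:solvable}.

The same list shows that no $3$-transitive group has an excluded composition factor.
\end{proof}

\end{document}
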